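\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ord}{ord}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\mathbf G}
\newcommand{\bD}{\mathbf D}
\newcommand{\cD}{\mathcal D}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Four-manifolds with harmonic curvature]{Compact Four-Manifolds with Harmonic Curvature and Nonnegative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
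We solve the classification problem for compact four-manifolds with harmonic curvature when the scalar curvature is nonnegative. Every such manifold is Einstein, conformally flat, locally reducible, or locally one of Derdzinski's warped products of surfaces. No symmetry or pinching is assumed. In particular, on a compact simply connected four-manifold other than $S^2\times S^2$, such a metric is Einstein. The proof studies the singularities of the Ricci eigenframe of a hypothetical further example. A weighted index formula produces a singular surface of positive index. A local rigidity argument along this surface then produces Killing fields that are incompatible with compactness.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M^4,g)$ be a connected Riemannian manifold without boundary, with curvature tensor $R$, Weyl tensor $W$ and scalar curvature $s$. It has \emph{harmonic curvature} if
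\[
 \nabla^iR_{ijkl}=0,
\]
that is, if its Levi--Civita connection is a Yang--Mills connection. Equivalently, $\Ric$ is a Codazzi tensor; equivalently again, $\dv W=0$ and $s$ is constant. See \cite[Chapter~16]{Besse}. The known compact examples have the following local types.
\begin{enumerate}[label=(\alph*)]
\item Einstein metrics.
\item Conformally flat metrics of constant scalar curvature.
\item Products of a line and a conformally flat three-manifold of constant scalar curvature.
\item Products of two surfaces of constant curvature.
\item Metrics $(K+c)^{-2}(h+h^c)$ on a product of surfaces. Here $h^c$ has constant curvature $c$, the metric $h$ has curvature $K$, the function $K+c$ has no zeros, and $(K+c)^3+3(K+c)\Delta K-6|dK|^2$ is constant.
\end{enumerate}
Type (e) was found by Derdzinski \cite{D88}; see also \cite{DP2}. We call a metric with harmonic curvature \emph{standard} if every point has a neighborhood of one of these types, and \emph{nonstandard} otherwise.

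The classification problem asks whether every compact example is standard \cite{D25}. It is a global problem: Derdzinski--Piccione \cite{DP1} constructed complete nonstandard metrics and asked whether their Ricci eigenvalue structure can occur on a compact manifold. We answer the question for $s\geq0$.

\subsection{Classification for nonnegative scalar curvature}

Bourguignon \cite{Bourguignon} proved that a compact oriented example of nonzero signature is Einstein. Derdzinski treated the metrics whose self-dual Weyl tensor $W^+$ has a multiple eigenvalue everywhere \cite{D88}. He later showed that a nonstandard metric generically has four distinct Ricci eigenvalues and orthogonal coordinates along its Ricci eigendirections \cite{D25}.

The other results known to us need a curvature inequality. Nonnegative sectional curvature forces $\nabla\Ric=0$ \cite[Chapter~16]{Besse}. For $s>0$ there are rigidity theorems under integral or pointwise pinching \cite{Gursky,Fu,CaoRibeiro}. Recently Lai--Wu \cite{LaiWu} reduced the problem for nonnegative second intermediate Ricci curvature to the case of four distinct positive Ricci eigenvalues, which they left open. Our main theorem uses only the sign of the constant $s$.

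\begin{theorem}\label{main}
Every compact four-manifold with harmonic curvature and nonnegative scalar curvature is standard.
\end{theorem}

All five types occur on compact manifolds with $s>0$; for (e), see \cite{D88}. The following consequence covers, for example, $S^4$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, where Bourguignon's theorem gives no information.

\begin{corollary}\label{simply}
Let $(M^4,g)$ be compact and simply connected, with harmonic curvature and $s\geq0$. Then either $g$ is Einstein, or $M$ is diffeomorphic to $S^2\times S^2$ and $g$ has type \textup{(d)} or \textup{(e)}.
\end{corollary}

\subsection{Umbilic leaves and Killing fields}

The four Ricci eigenlines of a nonstandard metric form an orthogonal net on a dense open set. Away from the zeros of $W$, this net is singular only along surfaces around which two of the lines wind. We call these surfaces \emph{umbilic leaves}; each has an index in $\frac12\mathbb Z$ (Section~\ref{net}). A nonzero Killing field is \emph{principal} if it is a Ricci eigenvector wherever it does not vanish. The next theorem holds for either sign of $s$.

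\begin{theorem}\label{anysign}
A compact nonstandard four-manifold has no umbilic leaf of positive index, and its universal cover has no principal Killing field.
\end{theorem}

Theorem~\ref{main} follows by combining this with an index formula. Let $A,B,C$ be the eigenvalues of $W^+$, let $\rho^2=A^2+B^2+C^2$, and let $X=-\sum_i\nabla_{e_i}e_i$ for a Ricci eigenframe $e_i$. We show that
\begin{equation}\label{weighted}
 \dv(\rho^{2/3}X)=-\rho^{2/3}\Bigl(\frac s2+\frac{|dA|^2+|dB|^2+|dC|^2}{3\rho^2}\Bigr).
\end{equation}
Each umbilic leaf adds to this divergence a measure with the sign of its index, while the zeros of $W$ add nothing. Hence $s\geq0$ forces a leaf of positive index.

For Theorem~\ref{anysign} we use Hopf's observation \cite{Hopf} that zeros of holomorphic quadratic differentials have negative index. Along a leaf of positive index, it removes the holomorphic freedom from the Bianchi identities. We deduce that the leaf has a symmetry, and that this symmetry extends to a principal Killing field. By compactness, such a field must have a rotation axis. Along the axis the curvature satisfies an overdetermined system of ordinary differential equations, which we analyze by Puiseux expansions. The outcome is three commuting Killing fields, and they cannot all have axes.

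\begin{remark}
The classification for $s<0$ is not settled here. The sign of $s$ is used only in Proposition~\ref{positiveleaf}.
\end{remark}

\subsection*{Plan of the paper}
Section~\ref{net} recalls the structure equations and defines the umbilic leaves. Section~\ref{index} proves the index formula. Section~\ref{leaf} constructs a Killing field along a leaf of positive index, and Section~\ref{axis} treats rotation axes. The main results are proved in Section~\ref{global}.

\section{The Ricci net and its umbilic leaves}\label{net}

Until the end of Section~\ref{axis}, $(M,g)$ is nonstandard. Passing to a cover, we assume that it is oriented. By DeTurck--Goldschmidt \cite{DG}, the metric is real-analytic.

\subsection{Structure equations}

Let $S=\frac12(\Ric-\frac s6g)$ be the Schouten tensor. Its trace $\tau=s/6$ is constant. We use the following result, in the numbering of the arXiv version.

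\begin{theorem}[{\cite[Lemma~1.1, Theorems~1.2 and~1.3]{D25}}]\label{structure}
A nonstandard metric is locally irreducible. On a dense open set, $S$ has four distinct eigenvalues $\mu_i$ and $W^+$ has three distinct eigenvalues. There one has local coordinates with $g=\sum_ie^{2h_i}dx_i^2$ whose frame $e_i=e^{-h_i}\partial_i$ diagonalizes $S$, and in which each $e_i\wedge e_j$ is an eigenvector of $W$, with eigenvalue $W_{ij}$. For distinct $i,j,k,l$,
\begin{equation}\label{compat}
 Z_{ijk}\,\partial_i\partial_jh_k=Z_{ijl}\,\partial_i\partial_jh_l,
\end{equation}
where $Z_{ijk}:=W_{ij}(\mu_i-\mu_j)+W_{jk}(\mu_j-\mu_k)+W_{ki}(\mu_k-\mu_i)$.
\end{theorem}

In \cite{D25}, the second derivatives in \eqref{compat} are written out by means of \eqref{darboux} below. By continuity, such coordinates exist throughout the set $M_0$ where $S$ has simple spectrum.

Write $h_{i,j}=\partial_jh_i$ and $a_{ij}=e_jh_i$. The sectional curvatures are $K_{ij}=W_{ij}+\mu_i+\mu_j$. For distinct indices, without summation,
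\begin{align}
 h_{i,jk}&=h_{i,j}h_{j,k}+h_{i,k}h_{k,j}-h_{i,j}h_{i,k},\label{darboux}\\
 K_{ij}&=-e_ja_{ij}-a_{ij}^2-e_ia_{ji}-a_{ji}^2-a_{ik}a_{jk}-a_{il}a_{jl},\label{gauss}\\
 \partial_j\mu_i&=h_{i,j}(\mu_j-\mu_i),\label{codazzi}\\
 \partial_kW_{ij}&=h_{i,k}(W_{jk}-W_{ij})+h_{j,k}(W_{ik}-W_{ij}).\label{bianchi}
\end{align}
The first two equations are the curvature formulas for an orthogonal metric with diagonal curvature tensor. The last two are the Codazzi equation and the second Bianchi identity. Equation~\eqref{bianchi} also holds with $K$ in place of $W$. Both $W^+$ and $W^-$ have the eigenvalues
\[
 A=W_{12}=W_{34},\qquad B=W_{13}=W_{24},\qquad C=W_{14}=W_{23},\qquad A+B+C=0.
\]

\subsection{Umbilic leaves}

Let $o\in M$ with $W(o)\neq0$. Then $W^\pm$ have a simple eigenvalue near $o$, which we label $A$. The two eigenforms define commuting complex structures. The eigenspaces of their product give an analytic orthogonal splitting $TM=N\oplus T$. On $M_0$ we have $N=\langle e_1,e_2\rangle$ and $T=\langle e_3,e_4\rangle$, so both plane fields are integrable. Choose coordinates $(z,x)\in\mathbb R^2\times\mathbb R^2$ centered at $o$, with $N=\ker dx$ and $T=\ker dz$.

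Call an analytic endomorphism of $N$ \emph{diagonal} if it is diagonal in $e_1,e_2$ on $M_0$. Put
\[
 G=B-C,\qquad D=\mu_1-\mu_2,\qquad \bG=\operatorname{diag}(G,-G),\qquad \bD=\operatorname{diag}(D,-D).
\]
The endomorphism $\bD$ is twice the trace-free part of $S_N:=S|_N$, so it is analytic. So is $\bG$ wherever $e_3$ extends analytically, since it is twice the trace-free part of $W(\cdot,e_3,\cdot,e_3)|_N$.

\begin{lemma}\label{generator}
There is a trace-free diagonal endomorphism $J=J(z)$, with coprime entries in the frame $\partial_z$, such that every trace-free diagonal endomorphism is an analytic multiple of $J$.
\end{lemma}

\begin{proof}
Near a point of $M_0$, the coordinates $z$ are functions of $x_1,x_2$. Thus, in the frame $\partial_z$, the lines $\mathbb Re_1$ and $\mathbb Re_2$ do not depend on $x$. By analyticity, $\bD(z,x)$ and $\bD(z,x')$ are always linearly dependent. Choose $x'$ with $\bD(\cdot,x')\not\equiv0$, and let $J$ be this matrix divided by the greatest common divisor of its entries. The last assertion follows from unique factorization of analytic germs.
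\end{proof}

Let $\pm\eps$ be the eigenvalues of $J$ on $e_1,e_2$, so that $\eps^2=-\det J$. If $J(0)\neq0$, the two eigenlines extend analytically across $o$. Otherwise $z=0$ is an isolated complex zero of $J$, and we call $\Sigma=\{z=0\}$ an \emph{umbilic leaf}. Its \emph{index} is the Poincar\'e index of the line field $\mathbb Re_1$ at $z=0$. On $\Sigma$ we have $G=D=0$ and $A\neq0$.

The same construction applies with $N$ and $T$ interchanged. In $\{W\neq0\}$, the net is therefore analytic outside a locally finite union of umbilic leaves.

\section{A weighted index formula}\label{index}

The aim of this section is the following result.

\begin{proposition}\label{positiveleaf}
If $M$ is compact and $s\geq0$, there is an umbilic leaf of positive index.
\end{proposition}

\subsection{The pointwise identity}

On $M_0$, set
\[
 X_A=a_{21}e_1+a_{12}e_2+a_{43}e_3+a_{34}e_4 .
\]
Define $X_B$ and $X_C$ in the same way from the pairs $13,24$ and $14,23$. Their sum is $X=-\sum_i\nabla_{e_i}e_i$. These fields are Riemannian counterparts of the connection one-forms used by Ferrando--S\'aez \cite{FS}. The weight $|W|^{2/3}$ is that of \cite{D83,Gursky}.

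\begin{lemma}
Identity \eqref{weighted} holds on $M_0$.
\end{lemma}

\begin{proof}
Put $p=B-C$, $q=C-A$, $r=A-B$. Equations \eqref{gauss} and \eqref{bianchi} give
\begin{equation}\label{divXA}
 \dv X_A=-2A-\tau+\langle X_A,X_B+X_C\rangle-\langle X_B,X_C\rangle,\qquad \nabla A=qX_B-rX_C,
\end{equation}
and the cyclic permutations of these formulas. With cyclic sums,
\[
 \dv X=-3\tau+\sum\langle X_B,X_C\rangle,\qquad \nabla\rho^2=-2\sum p^2X_A .
\]
It remains to check that
\[
 \rho^2\sum\langle X_B,X_C\rangle-\frac23\Bigl\langle X,\sum p^2X_A\Bigr\rangle=-\frac13\sum|qX_B-rX_C|^2 .
\]
The coefficient of $|X_A|^2$ is $-\frac23p^2$ on both sides. The coefficients of $\langle X_A,X_B\rangle$ agree because $\rho^2=\frac23(p^2+pq+q^2)$.
\end{proof}

\subsection{Contributions of the singular set}

\begin{lemma}\label{singular}
Let $M$ be compact.
\begin{enumerate}[label=(\roman*)]
\item The functions $a_{ij}$ are integrable, and the flux of $X$ through $\{\rho=t\}$ is an essentially bounded function of $t$.
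\item In $\{W\neq0\}$, the distributional divergence of $X$ is its pointwise divergence plus, on each umbilic leaf, $2\pi$ times the index times the area measure.
\end{enumerate}
\end{lemma}

\begin{proof}
The Ricci eigenframes over $M_0$ form a four-dimensional semianalytic subset $\mathcal G$ of the compact orthonormal frame bundle. In a bounded subanalytic family of sets of dimension at most $k$, the $k$-dimensional volumes are uniformly bounded \cite{Hardt}. Hence $\mathcal G$ has finite volume, and the three-dimensional slices $\mathcal G\cap\{\rho=t\}$ have bounded volume.

The connection forms $\omega^{ij}$ and the tautological forms $\theta^i$ are smooth on the frame bundle. Moreover, $*X^\flat$ is a constant multiple of the pullback of $\sum\operatorname{sgn}(ijkl)\,\omega^{ij}\wedge\theta^k\wedge\theta^l$ by an oriented eigenframe. This proves (i).

For (ii), use the splitting $N\oplus T$. The components of $X_B$ and $X_C$ belong to the second fundamental forms of the two foliations, so they are bounded. On a leaf of $N$, the field $a_{21}e_1+a_{12}e_2$ is the connection form of $(e_1,e_2)$ rotated by a right angle. That form is $d\phi$ plus a smooth form, where $\phi$ is the angle of $e_1$ in a smooth frame. Since $d\phi$ is integrable, there are radii $r\to0$ with $r\oint_{|z|=r}|d\phi|\to0$. This is locally uniform in $x$, because the line $\mathbb Re_1$ does not depend on $x$. Stokes' theorem outside these tubes gives the stated measure. The field $a_{43}e_3+a_{34}e_4$ is treated in the same way.
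\end{proof}

\begin{proof}[Proof of Proposition~\ref{positiveleaf}]
Suppose that no index is positive. Let $\chi$ increase from $0$ on $[0,t]$ to $1$ on $[2t,\infty)$. Pair $\dv(\rho^{2/3}X)$ with $\chi(\rho)$. By \eqref{weighted}, Lemma~\ref{singular} and the coarea formula,
\[
 \int_M\chi(\rho)\rho^{2/3}\Bigl(\frac s2+\frac{|dA|^2+|dB|^2+|dC|^2}{3\rho^2}\Bigr)
 \leq\int_M\chi'(\rho)\rho^{2/3}\langle X,\nabla\rho\rangle=O(t^{2/3}).
\]
Letting $t\to0$ shows that $s=0$ and that $A,B,C$ are constant. They are distinct by Theorem~\ref{structure}, so the net has no singularities. By \eqref{divXA}, $pX_A=qX_B=rX_C=:U$, and
\[
 \dv X_A=-2A-\frac{2p|U|^2}{pqr}.
\]
Since $Ap+Bq+Cr=0$, we obtain $\dv(AX_A+BX_B+CX_C)=-2\rho^2<0$. This is impossible on a compact manifold.
\end{proof}

\section{Killing fields along leaves of positive index}\label{leaf}

In this section $\Sigma=\{z=0\}$ is an umbilic leaf of positive index. Compactness is not used. We work near a generic point of $\Sigma$, and shrink $\Sigma$ so that each analytic function considered is either identically zero or nowhere zero on it. In particular, $e_3,e_4$ are analytic near $\Sigma$, and we may take $x=(x_3,x_4)$ with
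\[
 g=g_N+e^{2h_3}dx_3^2+e^{2h_4}dx_4^2 .
\]
Here $d$, $\dv$, $\nabla$ and $\Hess$ act along the leaves of $N$, and $\ord$ is the order of vanishing along $\Sigma$. Put $f_j=dh_j|_\Sigma$ for $j=3,4$.

\begin{proposition}\label{killing}
After ordering and reparametrizing $x_3,x_4$, the field $\partial_4$ is a Killing field. If $f_3=f_4$ and $A$ is constant on $\Sigma$, both $\partial_3$ and $\partial_4$ can be made Killing fields.
\end{proposition}

\subsection{Equations near the leaf}

Set
\[
 \alpha=\tfrac32A,\qquad \sigma=\mu_3+\mu_4-\mu_1-\mu_2,\qquad \delta=\mu_3-\mu_4 .
\]
The endomorphism $\kappa_j=\frac12g_N^{-1}\partial_jg_N$ has eigenvalues $h_{1,j},h_{2,j}$. By Lemma~\ref{generator}, there are analytic functions $\gamma,\beta,\bar\kappa_j,k_j$ with
\[
 \bG=\gamma J,\qquad \bD=\beta J,\qquad \kappa_j=\bar\kappa_j+\tfrac12k_jJ .
\]
The components of $\dv\bG$ are $\partial_1G+2h_{2,1}G$ and $-\partial_2G-2h_{1,2}G$. Equations \eqref{darboux}--\eqref{bianchi} therefore give
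\begin{gather}
 \dv\bG=\alpha\,d(h_4-h_3)-\tfrac12\bG\,d(h_3+h_4),\label{divG}\\
 d\mu_j=(S_N-\mu_j)\,dh_j,\qquad \dv\bD=-d(\mu_3+\mu_4),\label{divD}\\
 d\bar\kappa_j=\tfrac12\dv(k_jJ)+(\bar\kappa_j-\tfrac12k_jJ)\,dh_j,\label{divk}\\
 dh_{4,3}=(\kappa_3-h_{4,3})\,dh_4+h_{4,3}\,dh_3,\label{mixed}\\
 \partial_3\gamma=-\alpha k_3-(\bar\kappa_3+2h_{4,3})\gamma,\label{transportG}\\
 \Hess h_3+dh_3\otimes dh_3=-\mathbf K_3-e^{-2h_3}(\partial_3\kappa_3+\kappa_3^2-h_{3,3}\kappa_3)-e^{-2h_4}h_{3,4}\kappa_4,\label{hess}
\end{gather}
where $\mathbf K_3=\operatorname{diag}(K_{13},K_{23})=S_N+\mu_3-\frac12A+\frac12\bG$. The indices $3,4$ may be interchanged in all statements, provided that $\bG$, $\gamma$ and $\delta$ change sign.

On $\Sigma$, put $\ell=-\frac13\log|A|$ and $\ell_j=\partial_j\ell$. By \eqref{bianchi}, $\kappa_j=\ell_j$ on $\Sigma$. After a linear change of $z$, we thus have $g_N=e^{2\ell}|dz|^2$ along $\Sigma$. By \eqref{hess}, $\Hess h_j+dh_j\otimes dh_j=b_jg_N$ on $\Sigma$ for some functions $b_j$. The following equations hold on $\Sigma$:
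\begin{gather}
 \partial_3\sigma=-2\ell_3(\sigma+\delta),\qquad \partial_3\delta=-\ell_3(\sigma+\delta)-2h_{4,3}\delta,\label{sigmadelta}\\
 K_{1j}=-b_j-e^{-\ell}(\Hess_\Sigma e^\ell)(e_j,e_j),\qquad K_\Sigma=K_{34}+\langle f_3,f_4\rangle,\label{leafcurv}\\
 \alpha(f_4-f_3)=\gamma c,\qquad (\sigma+\delta)f_3+(\sigma-\delta)f_4=2\beta c.\label{linearparts}
\end{gather}
Here $K_\Sigma$ is the Gauss curvature of $\Sigma$ and $K_{34}=A+\frac12(\tau+\sigma)$. The covector $c=\dv J|_\Sigma$ has constant components, because $J(0)=0$.

\subsection{The first normal derivatives}

Positivity of the index enters only through the next lemma.

\begin{lemma}\label{hopf}
If $f\not\equiv0$ is analytic, then $\ord\dv(fJ)=\ord(fJ)-1$.
\end{lemma}

\begin{proof}
Otherwise, for generic $x$, the lowest-order term of $fJ$ is a nonzero symmetric trace-free field on the Euclidean plane with zero divergence. It then has the form $\operatorname{Re}(c_0z^mdz^2)$. Hence the eigenlines of $J$ have index $-m/2\leq0$.
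\end{proof}

\begin{lemma}\label{orders}
Let $n=\ord\bG$.
\begin{enumerate}[label=(\roman*)]
\item We have $k_jJ=O(|z|^n)$. Either $n=1$ and $f_3\neq f_4$, or $n=2$, $f_3=f_4$ and $b_3\neq b_4$.
\item The functions $\sigma,\delta$ do not both vanish on $\Sigma$. If one of them does, $\ell$ is constant. If $\delta$ does, $n=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $n$ is finite by Theorem~\ref{structure}, and \eqref{transportG} gives $k_jJ=O(|z|^n)$. By Lemma~\ref{hopf} and \eqref{divG}, $\ord d(h_3-h_4)=n-1$. Subtract the two versions of \eqref{hess}. The terms $S_N$ cancel, so the trace-free part of $\Hess(h_3-h_4)$ is $O(|z|^{n-1})$. The Taylor term of degree $n$ of $h_3-h_4$ is therefore a nonzero polynomial with vanishing trace-free Hessian. This forces $n\leq2$ and proves (i).

Suppose that $\sigma=\delta=0$ on $\Sigma$, and let $m\geq1$ be the order of the trace-free part of $S$. By \eqref{divD}, $d\mu_j$ and $\dv\bD$ are $O(|z|^m)$. Hence $\sigma$ and $\delta$ are $O(|z|^{m+1})$, and so is $\bD$ by Lemma~\ref{hopf}. This is a contradiction. The second assertion of (ii) now follows from \eqref{sigmadelta}. For constant $\ell$, \eqref{leafcurv} gives $b_3-b_4=-\delta$, which proves the third.
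\end{proof}

\begin{lemma}\label{separation}
We have $dh_{4,3}=0$ on $\Sigma$. If $\delta\neq0$ on $\Sigma$, $k_3J=O(|z|^2)$ and $\ell_3f_3=0$, then
\[
 \kappa_3=\ell_3+O(|z|^2),\qquad dh_{4,3}=O(|z|^2).
\]
\end{lemma}

\begin{proof}
Put $\zeta=\alpha\delta+\frac12GD$ and $\eta=\alpha\beta+\frac12\gamma(\sigma+\delta)$. Then
\[
 Z_{123}=\eps\eta,\qquad Z_{134}=\zeta-\tfrac12\sigma G,\qquad Z_{234}=\zeta+\tfrac12\sigma G .
\]
The cases $(i,j)=(1,3)$ and $(2,3)$ of \eqref{compat} combine into
\begin{equation}\label{combined}
 (\tfrac12\sigma\bG-\zeta)\,dh_{4,3}=\eta\bigl(J\,d\bar\kappa_3-\tfrac14k_3\,d(\eps^2)-\tfrac12\eps^2dk_3\bigr).
\end{equation}
The right side is $O(|J|\,|\nabla\kappa_3|)$. If $\delta\neq0$, the endomorphism on the left is invertible. Under the additional hypotheses, \eqref{divk} gives $\nabla\kappa_3=O(|z|)$. This proves the lemma when $\delta\neq0$.

Now let $\delta=0$ on $\Sigma$. By Lemma~\ref{orders}, $\nu:=\frac12\sigma\gamma$ does not vanish. Choose an analytic orthonormal frame $\hat e_1,\hat e_2$ of $N$ and identify covectors with complex numbers. Then $d$ becomes $\mathsf d=\hat e_1+i\hat e_2$, and $J$ becomes $\xi\mapsto\varrho\bar\xi$ for a complex function $\varrho$. Let $I=(\varrho,\bar\varrho)$ be the ideal generated by the entries of $J$ in the ring of complex-valued analytic germs. Write $\equiv$ for congruence modulo $I$. Put $P=\bar{\mathsf d}\varrho$ and $Q=\mathsf d\varrho$, so that $\dv J\equiv P$ and $\mathsf d(\eps^2)=\bar\varrho Q+\varrho\bar P$.

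Suppose that $\xi=\mathsf dh_{4,3}$ is a unit. Then \eqref{combined} gives $\zeta\in I$, and hence $\delta\in I$. Since $J$ does not depend on $x$, also $\partial_3\delta\in I$. By \eqref{codazzi}, $\partial_3\delta\equiv-\sigma\bar\kappa_3$. Thus $\bar\kappa_3\in I$, and \eqref{divk} gives $\mathsf d\bar\kappa_3\equiv\frac12k_3P$.

Write $\zeta=\bar U\varrho+U\bar\varrho$ and $m=\frac14\eta k_3$. Modulo $I^2$, equation \eqref{combined} reads
\[
 \nu\varrho\bar\xi-(\bar U\varrho+U\bar\varrho)\xi=m(\varrho\bar P-\bar\varrho Q).
\]
As $\varrho$ and $\bar\varrho$ are coprime, $U\xi\equiv mQ$ and $\bar U\xi\equiv\nu\bar\xi-m\bar P$. Therefore
\[
 \xi\,\mathsf d\zeta\equiv\xi(\bar UQ+U\bar P)\equiv\nu\bar\xi Q .
\]
On the other hand, \eqref{divD} and \eqref{divG} give
\[
 \mathsf d\zeta\equiv\alpha\,\mathsf d\delta\equiv\tfrac12\sigma\alpha\,\mathsf d(h_4-h_3)\equiv\nu P .
\]
Hence $\xi P\equiv\bar\xi Q$, and so $P\bar P-Q\bar Q\in I$. Up to a unit, this is the Jacobian of $(\varrho,\bar\varrho)$ with respect to $z$. But the Jacobian of a holomorphic map germ $(\mathbb C^2,0)\to(\mathbb C^2,0)$ with an isolated zero does not lie in the ideal of its components \cite[\S5.11]{AGV}. Thus $\xi=0$ on $\Sigma$.
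\end{proof}

\subsection{Symmetry of the leaf}

\begin{lemma}\label{leafsym}
After ordering and reparametrizing $x_3,x_4$,
\begin{equation}\label{initial}
 \ell_4=0,\qquad h_{3,4}=O(|z|),\qquad h_{4,4}=O(|z|^2).
\end{equation}
If $n=2$ and $\ell$ is constant, this holds for both orderings.
\end{lemma}

\begin{proof}
By Lemma~\ref{separation}, $f_j$ depends only on $x_j$, and \eqref{mixed} gives
\begin{equation}\label{frel}
 \ell_3f_4=h_{4,3}(f_4-f_3),\qquad \ell_4f_3=h_{3,4}(f_3-f_4)\qquad\text{on }\Sigma .
\end{equation}
If $n=2$, then $f_3=f_4$ is constant and $\ell_jf_3=0$. In that case the second part of Lemma~\ref{separation} applies, by Lemma~\ref{orders}.

\step{Step 1. Constant $\ell$.}
If $n=2$, equation \eqref{mixed} gives $h_{4,3}\,d(h_3-h_4)=O(|z|^2)$. So $h_{4,3}=0$ on $\Sigma$, and likewise $h_{3,4}=0$. Taking $x_3,x_4$ to be arc lengths on $\Sigma$ gives \eqref{initial} for both orderings.

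If $n=1$, then $h_{4,3}=h_{3,4}=0$ on $\Sigma$ by \eqref{frel}, so $\Sigma$ is flat. By \eqref{sigmadelta} and \eqref{leafcurv}, $\langle f_3,f_4\rangle$ is constant. By \eqref{linearparts}, $f_j=f_0+\lambda_j(x_j)c$ with a constant $f_0\perp c$. Thus $\lambda_3(x_3)\lambda_4(x_4)$ is constant, and one factor, say $\lambda_4$, is constant. Again \eqref{initial} follows.

\step{Step 2. Separation of variables.}
From now on $\ell$ is not constant, so $\sigma\delta\neq0$. If $n=1$, equation \eqref{linearparts} gives $f_j=\lambda_jc$. If $n=2$, then $f_j=0$ and $dh_j=\lambda_j\,z\cdot dz+O(|z|^2)$, where $\lambda_j=e^{2\ell}b_j$. In both cases $\lambda_3\neq\lambda_4$, and $\lambda_j=\lambda_j(x_j)$ by Lemma~\ref{separation}. The lowest-order terms of \eqref{mixed} give, on $\Sigma$,
\begin{equation}\label{weights}
 h_{4,3}=a\ell_3,\qquad h_{3,4}=\bar a\ell_4,\qquad a:=\frac{\lambda_4}{\lambda_4-\lambda_3},\qquad \bar a:=1-a .
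\end{equation}
Equation \eqref{darboux} for $h_{1,34}$ now gives $\partial_3\partial_4\ell=0$. Comparing $\partial_3\partial_4\delta$ with $\partial_4\partial_3\delta$ by means of \eqref{sigmadelta} gives
\begin{equation}\label{isothermic}
 \ell_3\,\partial_4a=\ell_4\,\partial_3\bar a,\qquad\text{that is,}\qquad \ell_3\lambda_3\,\partial_4\lambda_4=\ell_4\lambda_4\,\partial_3\lambda_3 .
\end{equation}

\step{Step 3. One of $\ell_3,\ell_4$ vanishes.}
Suppose not, and reparametrize $x_3,x_4$ as $p,q$ so that $\ell=p+q$. If $\lambda_3\lambda_4\neq0$, then \eqref{isothermic} gives $\lambda_3=c_3e^{-\vartheta p}$ and $\lambda_4=c_4e^{-\vartheta q}$ for a constant $\vartheta$. Otherwise put $\vartheta=0$. In both cases $a_p=-a_q=\vartheta a\bar a$. By \eqref{weights}, the metric of $\Sigma$ is
\[
 e^{2\omega}\Bigl(\frac{dp^2}{U(p)}+\frac{dq^2}{V(q)}\Bigr),\qquad \omega_p=a,\quad\omega_q=\bar a .
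\]
Thus $K_\Sigma=-e^{-2\omega}F$, where $F=\vartheta a\bar a(U+V)+\frac12(aU'+\bar aV')$. For all $U$ and $V$, differentiation gives $F_{pq}+\vartheta(\bar aF_p+aF_q)=2\vartheta^2a\bar aF$. Equivalently,
\[
 \cD K_\Sigma=0,\qquad \cD:=\partial_p\partial_q+(2+\vartheta)(\bar a\partial_p+a\partial_q)+2(2-\vartheta)(1+\vartheta)a\bar a .
\]
By \eqref{leafcurv}, for some constant $c_0$,
\[
 K_\Sigma=A+\tfrac12\tau+\tfrac12\sigma+c_0e^{-(2+\vartheta)\ell}.
\]
The four terms are eigenfunctions of $\partial_p+\partial_q$, with eigenvalues $-6$, $0$, $-4$ and $-4-2\vartheta$. This operator commutes with $\cD$, so $\cD$ annihilates each eigencomponent. From $A=\pm e^{-3\ell}$ and \eqref{sigmadelta},
\begin{align*}
 \cD A&=\bigl(3(1-\vartheta)+2(2-\vartheta)(1+\vartheta)a\bar a\bigr)A,\\
 \cD\sigma&=-2(1+\vartheta)\bigl(\sigma+(\bar a-a)\delta-(2-\vartheta)a\bar a\sigma\bigr).
\end{align*}

If $\vartheta=1$, then $\cD\sigma=0$, that is, $(1-a\bar a)\sigma=(a-\bar a)\delta$. Differentiating in $p$ and eliminating $\sigma$ gives $a\bar a\delta=0$. This is false, since $\lambda_3\lambda_4\neq0$ here.

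If $\vartheta\neq1$, then $\cD A=0$, so $a\bar a$ is a nonzero constant. Hence $\vartheta=0$ and $a\bar a=-\frac34$. We may assume that $a=\frac32$. Then $-\cD\sigma=5\sigma-4\delta$ is a constant multiple of $e^{-2\ell}$. Applying $\partial_p+2$ gives $\delta=2\sigma$. Now $0=\partial_p(\delta-2\sigma)=3\sigma$, again a contradiction.

\step{Step 4. Conclusion.}
We may assume that $\ell_4=0\neq\ell_3$. By \eqref{weights} and \eqref{isothermic}, $h_{3,4}=0$ and $h_{4,34}=0$ on $\Sigma$. Reparametrize $x_4$ so that $h_{4,4}=0$ on $\Sigma$. It remains to prove $\partial_4f_4=0$. This is clear if $n=2$, and follows from \eqref{isothermic} if $\lambda_3\neq0$.

We exclude the case $n=1$, $\lambda_3=0$. There $a=1$ and $\gamma=\alpha\lambda_4$ on $\Sigma$, so \eqref{transportG} gives $k_3=0$ on $\Sigma$. By Lemma~\ref{separation}, both $dh_{4,3}$ and $\kappa_3-h_{4,3}$ are $O(|z|^2)$. Hence \eqref{mixed} gives $b_3=0$. The metric of $\Sigma$ can be written $dx_3^2+e^{2\ell}dx_4^2$, so \eqref{leafcurv} gives $K_{13}=K_\Sigma=K_{34}$. This says that $2\alpha=\delta-\sigma$. But $\partial_3\alpha=-3\ell_3\alpha$, whereas $\partial_3(\delta-\sigma)=-\ell_3(\delta-\sigma)$. Hence $\alpha=0$, a contradiction.
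\end{proof}

\subsection{Propagation off the leaf}

\begin{proof}[Proof of Proposition~\ref{killing}]
By Lemma~\ref{leafsym}, it suffices to show that \eqref{initial} makes $\partial_4$ a Killing field. We prove by induction on $m\geq1$ that
\begin{equation}\label{induction}
 \kappa_4=O(|z|^m),\qquad h_{3,4}=O(|z|^m).
\end{equation}
The case $m=1$ is contained in \eqref{initial}. Assume \eqref{induction}. By \eqref{codazzi} and \eqref{bianchi}, the $x_4$-derivatives of $g_N$, $S_N$, $\mu_3$, $\mu_4$, $A$ and $\bG$ are $O(|z|^m)$. So is $\partial_4\kappa_3=\partial_3\kappa_4$. The $x_4$-derivatives of the Christoffel symbols of $g_N$ are $O(|z|^{m-1})$.

Equation \eqref{mixed}, with $3,4$ interchanged, gives $h_{3,4}=O(|z|^{m+1})$. Differentiating the $h_4$-version of \eqref{hess} in $x_4$ gives
\[
 \Hess h_{4,4}=O\bigl(|z|^{m-1}+|dh_{4,4}|+|\partial_3h_{4,4}|\bigr).
\]
Since $\ord h_{4,4}\geq2$, it follows that $h_{4,4}=O(|z|^{m+1})$.

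Now differentiate \eqref{divG} in $x_4$. As $\bG=O(|z|)$, we obtain $\dv(\partial_4\bG)=O(|z|^m)$. Since $\partial_4\bG=(\partial_4\gamma)J$, Lemma~\ref{hopf} gives $\partial_4\bG=O(|z|^{m+1})$. Then $k_4J=O(|z|^{m+1})$ by \eqref{transportG}, and $\bar\kappa_4=O(|z|^{m+1})$ by \eqref{divk}. This closes the induction. By analyticity, $\kappa_4$, $h_{3,4}$ and $h_{4,4}$ vanish identically.
\end{proof}

\section{Rigidity along a rotation axis}\label{axis}

Let $Y$ be a principal Killing field. Locally on $M_0$ it has the form $f\partial_i$, and the Killing equation makes $f$ a function of $x_i$. So $Y$ may be taken as a coordinate field. In particular $Y^\flat\wedge dY^\flat=0$ and $dY^\flat\wedge dY^\flat=0$. The components of its zero set are therefore totally geodesic surfaces, which we call its \emph{axes}.

\begin{proposition}\label{threefields}
Near a generic point of an axis of $Y$ there are two further principal Killing fields. The three fields commute and are mutually orthogonal. The two new fields are tangent to the axis and have constant nonzero length on it.
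\end{proposition}

\subsection{Reduction to ordinary differential equations}

\begin{lemma}\label{axisleaf}
Near a generic point, an axis $\Sigma$ is an umbilic leaf of index one with $f_3=f_4=0$.
\end{lemma}

\begin{proof}
Suppose that $W$ vanishes along $\Sigma$, to order $m\geq1$. At a generic point, its leading Taylor term $\widehat W\neq0$ depends only on the normal variable $z$. It is invariant under rotations of $z$, and satisfies the Euclidean Bianchi and divergence equations. Use indices $a,b$ for normal directions and $j,k$ for tangent ones. The second Bianchi identity gives $\widehat W_{jk\cdot\cdot}=0$. Since $\widehat W$ commutes with the Hodge star, also $\widehat W_{ab\cdot\cdot}=0$. For fixed $j,k$, the remaining components $\widehat W_{ajbk}$ are then symmetric, trace-free and divergence-free in $a,b$. They have the form $\operatorname{Re}(c_0z^mdz^2)$, and rotation invariance forces $c_0=0$. This is a contradiction.

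So $W\neq0$ at a generic point of $\Sigma$. By rotation invariance, $W^\pm$ have a double eigenvalue there, and $N\oplus T$ is the splitting into normal and tangent planes. One eigenline of $J$ is spanned by $Y$, so the index is one. The covectors $f_j$ are rotation invariant, hence zero.
\end{proof}

Suppose that $\ell$ is not constant on $\Sigma$. By Section~\ref{leaf}, we then have $n=2$ and $\delta\neq0$, the field $\partial_4$ is a Killing field, $\ell=\ell(x_3)$, and $\lambda_4$ is constant. Let a prime denote $d/d\ell$. Put $b=b_4=\lambda_4e^{-2\ell}$ and, on $\Sigma$,
\begin{equation}\label{odevars}
 w=\sigma+\delta,\qquad y=a\delta,\qquad L=\tfrac12(3A+w),\qquad V=\tfrac12(A+\delta-\tau)-b .
\end{equation}
Thus $L=K_{34}-K_{14}$ and $V=-K_{14}-b$. By \eqref{sigmadelta} and \eqref{weights},
\begin{equation}\label{odelinear}
 \sigma'=-2w,\qquad \delta'=-w-2y,\qquad L'=-3L-y,\qquad V'=2b-L-y .
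\end{equation}

\begin{lemma}\label{axisode}
In this situation $b$, $y$ and $V$ are not identically zero. With $\Lambda=(y-L)/V$,
\begin{gather}
 \frac{y'}{y}=2-\frac{w+4y}{\delta}+\Lambda,\label{odeone}\\
 \Lambda\bigl(b(8\delta+\sigma)-4\delta L\bigr)+2y(\sigma+7\delta-2y)-12\delta L=0 .\label{odetwo}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. The constant $\lambda_4$ is nonzero.}
Otherwise $a=0$, so $h_4$ is constant on $\Sigma$. It is not constant on $M$, since $g$ is locally irreducible. Let $m=\ord dh_4\geq2$. As $\partial_4$ is a Killing field, $\Ric(e_4,e_4)=-\Delta_gh_4$. This vanishes on $\Sigma$, and by \eqref{divD} it is $O(|z|^{m+1})$. So the Taylor term of degree $m+1$ of $h_4$ is harmonic in $z$. It is also rotation invariant, hence zero, a contradiction. Thus $\lambda_4$, $b$, $a$ and $y$ are nonzero.

\step{Step 2. The first equation.}
Let $x_3$ be arc length on $\Sigma$. Put $h=h_4|_\Sigma$, $\nu=1/a=\delta/y$ and $\lambda=1-\nu=\lambda_3/\lambda_4$. With dots for $x_3$-derivatives, $\nu=\dot\ell/\dot h$, and \eqref{leafcurv} reads
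\[
 \dot\ell\dot h=V,\qquad \ddot\ell+\dot\ell^2=V+\nu b-\delta,\qquad \ddot h+\dot h^2=V+b-L .
\]
Hence $V\neq0$ and
\begin{equation}\label{odenu}
 \nu'=2\lambda-\nu\Lambda .
\end{equation}
By \eqref{odelinear}, this is equivalent to \eqref{odeone}.

\step{Step 3. The second equation.}
The net in $N$ is polar and does not depend on $x$. Use polar coordinates $(r,x_2)$ adapted to it, and take $x_1=t:=\lambda_4r^2$. There are functions $m_1,m_2,m_4$ of $x_3$ with
\begin{gather*}
 g_N=e^{2\ell}\bigl(e^{2m_1t+O(t^2)}dr^2+r^2e^{2m_2t+O(t^2)}dx_2^2\bigr),\\
 h_3=\tfrac12\lambda t+O(t^2),\qquad h_4=h+\tfrac12t+m_4t^2+O(t^3).
\end{gather*}
In particular $h_{2,1}=\frac1{2t}+m_2+O(t)$ and $|\nabla t|^2=4bt(1-2m_1t+O(t^2))$. Equations \eqref{divG} and \eqref{divD} give
\begin{equation}\label{GD}
 G=\tfrac14\alpha\nu t+O(t^2),\qquad D=\tfrac18(2\sigma-\nu w)t+O(t^2).
\end{equation}
Equation \eqref{transportG} gives $m_1'-m_2'=-\frac14(\nu'+2\lambda)$. Equation \eqref{darboux} for $h_{2,13}$ gives $2m_2'=m_1'-m_2'+\lambda$. By \eqref{odenu},
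\begin{equation}\label{mprime}
 m_1'-m_2'=\tfrac14\nu\Lambda-\lambda,\qquad m_2'=\tfrac18\nu\Lambda .
\end{equation}

We compute $\partial_tK_{24}$ at $t=0$ in two ways. By \eqref{gauss}, $K_{24}=-a_{21}a_{41}-a_{23}a_{43}$, so
\[
 -\partial_tK_{24}=b(4m_4+2m_2-2m_1)+V(m_2'-\lambda).
\]
By \eqref{bianchi} and \eqref{GD}, using $K_{14}-K_{24}=D-G$,
\[
 \partial_tK_{24}=\tfrac18(\sigma-\nu L)+\tfrac12(L-\sigma).
\]
Since $\nu\Lambda V=\delta-\nu L$, these give
\[
 8b(4m_4+2m_2-2m_1)=-\Phi,\qquad \Phi:=\delta-3\sigma+(4-2\nu)L-8\lambda V .
\]
From \eqref{odelinear} and \eqref{odenu},
\[
 \Phi'+2\Phi=2y-\sigma-7\delta+6\nu L+2\nu\Lambda L-16\lambda b .
\]
Using $b'=-2b$ and \eqref{mprime}, we obtain
\begin{equation}\label{mfour}
 32b\,m_4'=\nu\Lambda(4b-2L)+\sigma+7\delta-2y-6\nu L .
\end{equation}

Finally, $Z_{123}=\frac14\alpha\sigma t+O(t^2)$ and $Z_{134}=\alpha\delta+O(t)$. The coefficient of $t$ in \eqref{compat}, for $(i,j)=(1,3)$, gives $8\delta m_4'+\sigma m_2'=0$. Substituting \eqref{mprime} and \eqref{mfour} and multiplying by $8b/\nu$ yields \eqref{odetwo}.
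\end{proof}

\subsection{Inconsistency of the axis equations}

\begin{lemma}\label{noode}
Let $A$ and $b$ be nonzero constant multiples of $e^{-3\ell}$ and $e^{-2\ell}$, and let $\tau\in\mathbb R$. Define $w,L,V$ by \eqref{odevars}. Then \eqref{odelinear}--\eqref{odetwo} have no local analytic solution $(\sigma,\delta,y)$ with $\delta yV\not\equiv0$.
\end{lemma}

\begin{proof}
Let $\theta=-d/d\ell$, and put $u=y-\frac12w$, $v=w+y-3\delta$ and $E=2V-\delta=A-\tau-2b$. By \eqref{odelinear},
\begin{equation}\label{thetas}
 \begin{gathered}
 2w=\theta\sigma,\qquad 2\delta=(\theta-2)\sigma,\qquad 4y=\theta(\theta-3)\sigma,\qquad y=(\theta-3)L,\\
 4u=\theta(\theta-4)\sigma,\qquad 4v=(\theta-3)(\theta-4)\sigma .
 \end{gathered}
\end{equation}
Since $\theta v=(\theta-4)y$, equation \eqref{odeone} is equivalent to
\begin{equation}\label{odev}
 \theta v=\frac y\delta\Bigl(2v+\frac{2uE+3A\delta}{\delta+E}\Bigr).
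\end{equation}
Let $F$ be $V$ times the left side of \eqref{odetwo}. Then
\begin{align}
 F&=(y-L)\bigl(b(8\delta+\sigma)-4\delta L+12\delta V\bigr)-4Vuy\label{Fone}\\
 &=-2\delta uv+A\bigl(3\delta(v-y)-2uy\bigr)+bu(\sigma-4\delta+4y)\notag\\
 &\qquad-\tau u(6\delta-2y)+\tfrac32A\bigl(b(4\delta-\sigma)+6\tau\delta\bigr).\label{Ftwo}
\end{align}

\step{Step 1. Algebraic dependence.}
Let $\Bbbk=\mathbb C(e^\ell)$. Suppose that $\sigma$ and $\delta$ are algebraically independent over $\Bbbk$. The equation $F=0$ is quadratic in $y$, with leading coefficient $-4V$. So $y$ is a Puiseux series in $\delta$ without negative powers, with coefficients algebraic over $\Bbbk(\sigma)$. Then $\delta y'$ vanishes at $\delta=0$, and \eqref{odeone} gives $y(\sigma+4y)=0$ there. But for $\delta=0$ and $y\in\{0,-\frac14\sigma\}$, the coefficient of $\sigma$ in $F$ is $-\frac32Ab\neq0$. Hence $\sigma$ and $\delta$ are dependent.

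\step{Step 2. Asymptotic expansions.}
There are two cases.
\begin{enumerate}[label=(\Roman*)]
\item $\sigma$ is algebraic over $\Bbbk$. Expand all functions as Puiseux series in the infinitesimal $e^\ell$.
\item $\sigma$ is transcendental over $\Bbbk$. Then $\delta$, and hence $y$, is algebraic over $\Bbbk(\sigma)$. Expand all functions as Puiseux series in $1/\sigma$ whose coefficients are Puiseux series in $e^\ell$. Regard $1/\sigma$ as \emph{negligible}, meaning smaller than every power of $e^\ell$. The derivation acts as $\partial_\ell-2w\,\partial_\sigma$.
\end{enumerate}
The symbols $O$, $o$, $\ll$, $\asymp$ and $\sim$ refer to leading terms. Thus $A\gg b\gg1$.

In case (II), $w\gg\sigma$ would give $w'\asymp w^2/\sigma\gg w$. Then $y\gg w\sim\delta$ and $F\sim-2\delta y^2\neq0$. So $w=O(\sigma)$. Consequently, in both cases, each $f\neq0$ has an exponent $[f]\in\mathbb C$ with
\[
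 \theta f=([f]+o(1))f .
\]
Exponents add under multiplication, and $f\asymp\tilde f$ implies $[f]=[\tilde f]$. In case (I) they are rational, and $f\ll\tilde f$ means $[f]<[\tilde f]$.

\step{Step 3. The case $\sigma\gg A$.}
This includes case (II). By \eqref{Ftwo}, $\delta uv\ll\sigma^3$. Hence $[\sigma]\in\{0,2,3,4\}$ by \eqref{thetas}. The first three values can occur only in case (II).

Let $[\sigma]=4$. Then $\delta\sim y\sim\sigma$ and $u,v\ll\sigma$, so \eqref{Ftwo} gives $2uv\sim-3A\sigma$. Thus $v\gg A$ and $[u]+[v]=7$. Equation \eqref{odev} gives $[v]=2$, so $[u]=5$. The identity $(\theta-3)u=\theta v$ then gives $u\sim v$, a contradiction.

Let $[\sigma]=3$. Then $\delta\sim\frac12\sigma$, $w\sim\frac32\sigma$ and $y\ll\sigma$. Equation \eqref{odeone} gives $[y]=4$. As $y/\sigma$ is infinitesimal with positive exponent, it is negligible. Dividing \eqref{Ftwo} by $\sigma^2$ gives $v\sim-b$. But then \eqref{odev} shows that $\theta v$ is negligible, a contradiction.

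Let $[\sigma]=2$. Then $\delta\ll\sigma\sim w$ and $y=-\frac12w+O(\delta)$. Equation \eqref{odeone} gives $w/\delta+\Lambda=O(1)$. Hence $V\sim\delta$, that is, $\delta\sim E$. The same equation now gives $w/\delta-w/V=O(1)$, so $\delta-E$ is negligible. Up to negligible terms, \eqref{Ftwo} gives $F/\sigma^2=\delta-A+b+\tau=-b$, a contradiction.

Let $[\sigma]=0$. Then $\delta\sim-\sigma$ and $w,y\ll\sigma$. Equation \eqref{odeone} gives $[y]=-2$. By \eqref{Fone}, $y-L=O(uy/\sigma)\ll y$. But $(\theta-3)(y-L)=(\theta-4)y\sim-6y$, a contradiction.

\step{Step 4. The case $\sigma\ll A$.}
We are in case (I), and $\Lambda\sim-3$. For $\nu=\delta/y$, equation \eqref{odeone} reads $\nu'/\nu=2/\nu+1+o(1)$. The left side is bounded, and its constant term is negative if $\nu\gg1$. Hence $\nu\asymp1$, and then $\nu\sim-2$. By \eqref{thetas},
\[
 (\theta^2-2\theta-2)\sigma=2\delta+4y\ll\sigma .
\]
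So $[\sigma]=1\pm\sqrt3$, which is not rational.

\step{Step 5. The case $\sigma\asymp A$.}
Again we are in case (I). Here $\sigma\sim2\delta$, $w\sim3\delta$ and $j:=[y]<3$. Equation \eqref{odeone} gives $\Lambda=1-j+o(1)$, and $1-j\neq-3$. Since $L-3V\ll A$, this excludes $L\asymp A$. So $L\ll A$, and $y=(\theta-3)L$ gives $y\sim(j-3)L$. Dividing \eqref{odetwo} by $\delta$, we find
\[
 10\Lambda b\sim(70-22j)L .
\]
Thus $L=O(b)$ and $j\leq2$. Now $\theta V=L+y-2b\sim-2b$, so $V\sim-b$. Therefore $\Lambda b\sim L-y\sim(4-j)L$. The two expressions for $\Lambda b$ give $j=\frac52$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{threefields}]
By Lemmas~\ref{axisleaf}--\ref{noode}, the axis is a leaf of positive index on which $f_3=f_4=0$ and $A$ is constant. By Proposition~\ref{killing}, the coordinate fields $\partial_3$ and $\partial_4$ are Killing fields. They have all the stated properties.
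\end{proof}

\section{Global classification}\label{global}

We first show that on the universal cover of a compact manifold every principal Killing field has an axis. The integration below is the one used by Derdzinski--Piccione \cite[Theorem~1.4]{DP1} for global warped products.

\begin{lemma}\label{hasaxis}
Let $M$ be compact and nonstandard. Every principal Killing field $Y$ on its universal cover $\widetilde M$ has a zero.
\end{lemma}

\begin{proof}
Suppose that $Y$ has no zero. Killing fields that are pointwise proportional differ by a constant factor. So there are at most four lines of principal Killing fields, and the deck group permutes them. After passing to a finite cover of $M$, the line field $\mathbb RY$ and the vector field $\nabla\log|Y|$ descend to $M$.

Let $\xi$ be the image of $\nabla\log|Y|$ under the Jacobi operator of $Y/|Y|$. On $M_0$, with $Y=\partial_4$, we have $a_{i4}=0$ and $\xi=\sum_{i\leq3}K_{i4}a_{4i}e_i$. Since $K_{14}=W_{23}+\tau-\mu_2-\mu_3$, equations \eqref{codazzi} and \eqref{bianchi} give
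\[
 e_1K_{14}=a_{21}(K_{24}-K_{14})+a_{31}(K_{34}-K_{14}),
\]
and similarly for $e_2K_{24}$ and $e_3K_{34}$. By \eqref{gauss},
\[
 \dv\xi=\sum_{i\leq3}K_{i4}\Bigl(e_ia_{4i}+a_{4i}^2+\sum_{k\neq i,4}a_{ik}a_{4k}\Bigr)=-\sum_{i\leq3}K_{i4}^2 .
\]
Integration gives $K_{i4}=0$. By \eqref{darboux} and \eqref{gauss}, the Hessian of $|Y|$ vanishes on $Y^\perp$. A geodesic orthogonal to $Y$ at one point remains so. Along it $|Y|$ is affine and positive, hence constant. Thus $|Y|$ is constant and $g$ is locally reducible, contrary to Theorem~\ref{structure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{anysign}]
Local Killing fields extend to the simply connected analytic manifold $\widetilde M$ \cite{Nomizu}, and principal ones remain principal. By Proposition~\ref{killing}, it therefore suffices to prove the second assertion.

Let $Y_2$ be a principal Killing field on $\widetilde M$. By Lemma~\ref{hasaxis}, it has an axis $\Sigma$. Proposition~\ref{threefields} and analyticity give principal Killing fields $Y_3,Y_4$ on $\widetilde M$, tangent to $\Sigma$ and of constant nonzero length on it. The three fields commute and are orthogonal. The group that they generate is transitive on the unit normal bundle of $\Sigma$. Fix a geodesic $c$ with $c(0)\in\Sigma$ and $\dot c(0)\perp\Sigma$. It is orthogonal to all three fields, and it meets every orbit because $\Sigma$ is closed. By Lemma~\ref{hasaxis}, each $Y_i$ vanishes somewhere on $c$.

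No two of the fields vanish at the same point. Indeed, their derivatives would span a Cartan subalgebra of $\mathfrak{so}(4)$, which annihilates no nonzero vector. The third field would then vanish too, giving a three-dimensional abelian subalgebra of $\mathfrak{so}(4)$.

If $Y_i(c(t_0))=0$, the other two fields therefore span the tangent plane of the axis through $c(t_0)$. So $c$ is normal to this axis. The rotation through $\pi$ generated by $Y_i$ reverses $c$ about $t_0$ and preserves all three fields. Hence each function $|Y_k(c(t))|$ is even about every zero of any of them. These zeros are isolated. Let $t_1$ be the least positive one. By repeated reflection, only the field vanishing at $c(0)$ and the field vanishing at $c(t_1)$ have zeros on $c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A compact nonstandard manifold with $s\geq0$ has an umbilic leaf of positive index by Proposition~\ref{positiveleaf}. This contradicts Theorem~\ref{anysign}.
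\end{proof}

\begin{proof}[Proof of Corollary~\ref{simply}]
Suppose that $g$ is not Einstein. A compact simply connected conformally flat manifold of constant scalar curvature is a round sphere \cite{Kuiper,Obata}. So $g$ is not conformally flat. If $g$ is locally reducible, de Rham's theorem makes $M$ a product of compact simply connected factors, which must be two round $2$-spheres.

Otherwise, by Theorem~\ref{main} and analyticity, every point has a neighborhood of type (e). There $W\neq0$, and $|W|^{2/3}g$ is a constant multiple of $h+h^c$. The two factor distributions are determined by $W$ up to interchange. De Rham's theorem for $|W|^{2/3}g$ shows that $M$ is a product of two compact simply connected surfaces.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko, \emph{Singularities of differentiable maps, Vol.~I}, Birkh\"auser, 1985.

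\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bourguignon} J.-P. Bourguignon, \emph{Les vari\'et\'es de dimension 4 \`a signature non nulle dont la courbure est harmonique sont d'Einstein}, Invent. Math. \textbf{63} (1981), 263--286.

\bibitem{CaoRibeiro} X. Cao and E. Ribeiro Jr., \emph{Biorthogonal curvature pinching on four-manifolds}, arXiv:2612.44593.

\bibitem{D83} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

\bibitem{D88} A. Derdzi\'nski, \emph{Riemannian metrics with harmonic curvature on 2-sphere bundles over compact surfaces}, Bull. Soc. Math. France \textbf{116} (1988), 133--156.

\bibitem{D25} A. Derdzinski, \emph{Harmonic curvature in dimension four}, J. Korean Math. Soc. \textbf{62} (2025), 217--252; arXiv:2401.00585.

\bibitem{DP1} A. Derdzinski and P. Piccione, \emph{Maximally-warped metrics with harmonic curvature}, arXiv:1812.06027.

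\bibitem{DP2} A. Derdzinski and P. Piccione, \emph{Harmonic-curvature warped products over surfaces}, arXiv:2201.01695.

\bibitem{DG} D. DeTurck and H. Goldschmidt, \emph{Regularity theorems in Riemannian geometry II. Harmonic curvature and the Weyl tensor}, Forum Math. \textbf{1} (1989), 377--394.

\bibitem{FS} J.~J. Ferrando and J.~A. S\'aez, \emph{Type I vacuum solutions with aligned Papapetrou fields: an intrinsic characterization}, arXiv:gr-qc/0310070.

\bibitem{Fu} H.-P. Fu, \emph{On compact manifolds with harmonic curvature and positive scalar curvature}, arXiv:1512.00256.

\bibitem{Gursky} M.~J. Gursky, \emph{Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. \textbf{318} (2000), 417--431.

\bibitem{Hardt} R.~M. Hardt, \emph{Some analytic bounds for subanalytic sets}, Differential geometric control theory, Progr. Math. 27, Birkh\"auser, 1983, 259--267.

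\bibitem{Hopf} H. Hopf, \emph{Differential geometry in the large}, Lecture Notes in Math. 1000, Springer, 1983.

\bibitem{Kuiper} N.~H. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. \textbf{50} (1949), 916--924.

\bibitem{LaiWu} M. Lai and G. Wu, \emph{Constant rank theorems under intermediate Ricci curvature}, arXiv:2610.17691.

\bibitem{Nomizu} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

\bibitem{Obata} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

\end{thebibliography}

\end{document}
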